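\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[]{Optical Curvature and Uniqueness of Static AHE Metrics on 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each metric of non-negative curvature on $S^2$ is the spatial conformal infinity of exactly one static vacuum space-time with negative cosmological constant and no horizon. For a flat torus, the only such space-times are the AdS solitons. Both results follow from a minimum principle for the sectional curvature of the optical metric, derived from a pointwise form of Anderson's Chern-Gauss-Bonnet formula for the renormalized volume.
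\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction.}

Let $g$ be an asymptotically hyperbolic Einstein (AHE) metric on a 4-manifold $X$, so that $g$ is conformally compact and $\Ric_g=-3g$. Anderson \cite{A1} proved that its Weyl curvature $W$ and renormalized volume $V$ satisfy
\begin{equation}\label{e0.1}
\int_X|W|^2=8\pi^2\chi(X)-6V .
\end{equation}
The idea is that the boundary term in the Chern-Gauss-Bonnet formula cancels the divergence of the volume, and that the finite remainder measures the Weyl curvature. Here we apply this idea to the uniqueness of static metrics with a given conformal infinity.

Let $(\Sigma,\sigma)$ be a closed, connected, oriented surface with Gauss curvature $K_\sigma$. A \emph{static filling} of $(\Sigma,\sigma)$ consists of a compact connected 3-manifold $M$ with $\partial M=\Sigma$, a metric $h$ on $M$ inducing $\sigma$, and a defining function $\rho$ for $\Sigma$, such that
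\begin{equation}\label{e0.2}
g=\rho^{-2}(dt^2+h)
\end{equation}
satisfies $\Ric_g=-3g$ in the interior of $X=S^1\times M$. Both $h$ and $\rho$ are smooth up to the boundary, and the topology of $M$ is arbitrary. Two fillings are identified if they differ by an isometry which preserves $\rho$ and fixes $\Sigma$ pointwise. The metric $h$ is called the \emph{optical metric}.

On replacing $dt^2$ by $-dt^2$, one obtains the conformally compact static vacuum space-times with cosmological constant $-3$ and no horizon. The product form of the conformal infinity is no restriction, since $N^2dt^2+\sigma$ is conformal to $dt^2+N^{-2}\sigma$.

There are two basic examples. For anti-de Sitter (AdS) space, $h$ is the round hemisphere and $\rho$ is its height function. Next, let $\Sigma$ be a flat torus with a simple closed geodesic of length $\ell$. Write $\sigma=dx^2+dy^2$, with the geodesic in the $x$ direction. The \emph{AdS soliton} of Horowitz and Myers \cite{HM} is the solid torus
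\begin{equation}\label{e0.3}
h=f^{-1}d\rho^2+f\,dx^2+dy^2,\qquad f=1-(\rho/\rho_0)^3,\qquad 0\le\rho\le\rho_0=\frac{3\ell}{4\pi}.
\end{equation}

Our main result solves the static Dirichlet problem for all boundaries of non-negative curvature.

\begin{theorem}\label{t0.1}
Suppose $K_\sigma\ge0$.

(i) If $\Sigma=S^2$, then $(\Sigma,\sigma)$ has exactly one static filling, and $M$ is a ball.

(ii) If $\Sigma=T^2$, so that $\sigma$ is flat, then the static fillings are exactly the AdS solitons. There is one for each primitive class in $H_1(\Sigma,\mathbb Z)$, up to sign.
\end{theorem}

For the round sphere, (i) is the uniqueness theorem for AdS of Boucher, Gibbons and Horowitz \cite{BGH}, cf.\ also \cite{CH,Q,W}. Uniqueness near the round metric follows from work of Chang, Yang and Zhang \cite{CYZ}. Far from the round metric, Anderson, Chru\'sciel and Delay \cite{ACD} obtained static fillings by degree theory, for a class of boundary data containing those in (i). Recent compactness and existence results without the static condition are in \cite{CG,Lo,MWYZ}. A degree only counts solutions with signs, however, and to our knowledge uniqueness has remained open away from the round metric. It is the uniqueness in (i) that is new, although we also give an independent proof of existence.

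The uniqueness question in (ii) goes back to \cite{HM}. Galloway, Surya and Woolgar \cite{GSW} characterized the soliton assuming negative mass and a convexity condition at infinity. Brendle and Hung \cite{BH} proved the Horowitz-Myers energy inequality, which does not exclude static solutions of higher energy. A uniqueness statement for the soliton also appears in \cite{ACD}. As far as we know, its proof relies on extending Killing fields from conformal infinity, as in \cite[Thm.~2.4]{A2}, and Delay \cite{D} has recently shown that this principle fails in dimension nine. Our proof uses neither this principle nor any hypothesis on the mass or on convexity.

Both parts of Theorem \ref{t0.1} rest on the following estimate, which holds for every boundary metric and every genus.

\begin{theorem}\label{t0.2}
For any static filling of $(\Sigma,\sigma)$, the sectional curvature of the optical metric satisfies
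\begin{equation}\label{e0.4}
K_h\ \ge\ \min_\Sigma K_\sigma .
\end{equation}
If $K_\sigma\ge0$, the eigenvalues of the curvature operator of the Einstein metric $g$ lie in $[-\frac32,0]$.
\end{theorem}

These bounds are sharp. AdS gives equality in \eqref{e0.4}, and both $-\frac32$ and $0$ occur on the core of the soliton. The analogue of \eqref{e0.4} for the scalar curvature is known, cf.\ \cite{Q,HW}.

In \S1 we show that for static metrics the cancellation behind \eqref{e0.1} takes place pointwise, so that $|W|^2$ is the Laplacian of a function with known boundary values. In \S2 this is combined with the Bianchi identity for $W$ to prove Theorem \ref{t0.2} and Theorem \ref{t0.1}(ii). Theorem \ref{t0.1}(i) is proved in \S3 by a continuity argument modelled on the Weyl embedding problem \cite{N}. We make no uniqueness claim for fillings which have horizons or are not static, or when $K_\sigma$ is negative somewhere.

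\section{Chern-Gauss-Bonnet and the Optical Metric.}

Fix a static filling. Unless indicated otherwise, derivatives, norms and curvatures refer to $h$. Let $6S$ be the scalar curvature and $z$ the trace-free Ricci curvature, and put
\[
E=Sh-z,\qquad \xi=d\log\rho .
\]
For a unit vector $e$, the number $E(e,e)$ is the sectional curvature of the plane $e^\perp$. Denote the eigenvalues of $E$ by $K_1\le K_2\le K_3$. Then $z$ has eigenvalues $z_i=S-K_i$, and
\[
K_1+K_2+K_3=3S,\qquad Q:=K_1K_2+K_1K_3+K_2K_3=3S^2-\tfrac12|z|^2 .
\]

With $\bar g=dt^2+h$, the formula for a conformal change reads
\[
\Ric_g=\Ric_{\bar g}+2\rho^{-1}D^2\rho+(\rho^{-1}\Delta\rho-3\rho^{-2}|d\rho|^2)\bar g .
\]
The $dt^2$ component of the Einstein equation is thus $\rho\Delta\rho-3|d\rho|^2=-3$. Together with the remaining components, this gives
\begin{equation}\label{e1.1}
D^2\rho=-\tfrac12\rho\Ric,\qquad \Delta\rho=-3S\rho,\qquad |d\rho|^2+S\rho^2=1 .
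\end{equation}
In particular $|d\rho|=1$ and $D^2\rho=0$ on $\Sigma$, so $\Sigma$ is totally geodesic.

Let $e_i$ be an orthonormal eigenbasis of $E$. The Weyl operator of the product metric $\bar g$ has the eigenvectors $dt\wedge e_i$ and $e_j\wedge e_k$, where $\{i,j,k\}=\{1,2,3\}$, both with eigenvalue $-\frac12z_i$. Hence $|\bar W|^2=\frac12|z|^2$, and the curvature operator of $g$ has the eigenvalues
\begin{equation}\label{e1.2}
-1+\tfrac12\rho^2(K_i-S),\qquad i=1,2,3 .
\end{equation}

The first lemma is the familiar conformal covariance of the Bianchi identity $\delta W=0$, written out for \eqref{e0.2}.

\begin{lemma}\label{l1.1}
The tensor $B=z/\rho$ is a trace-free Codazzi tensor, i.e.\ $\nabla B$ is totally symmetric, and
\begin{equation}\label{e1.3}
dS=z(\xi)=B(d\rho).
\end{equation}
On $\Sigma$ one has $z=0$ and $K_1=K_2=K_3=S=K_\sigma$.
\end{lemma}

\begin{proof}
Differentiate the first equation of \eqref{e1.1} and commute derivatives. With the convention that $R_{ijij}$ is the sectional curvature, this gives
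\begin{equation}\label{e1.4}
\nabla_iR_{jk}-\nabla_jR_{ik}=-\xi_iR_{jk}+\xi_jR_{ik}-2R_{ijkl}\xi_l .
\end{equation}
Contracting $i$ with $k$ yields $-3dS=6S\xi-3\Ric(\xi)$, which is \eqref{e1.3}.

In dimension three, with $P=\frac12Sh+z$,
\[
R_{ijkl}\xi_l=P_{ik}\xi_j-P_{jk}\xi_i+P(\xi)_jh_{ik}-P(\xi)_ih_{jk}.
\]
Substitute this and $\Ric=2Sh+z$ in \eqref{e1.4}. By \eqref{e1.3}, the terms containing $h_{ik}$ and $h_{jk}$ cancel, leaving
\begin{equation}\label{e1.5}
\rho(\nabla_iz_{jk}-\nabla_jz_{ik})=\rho_iz_{jk}-\rho_jz_{ik}.
\end{equation}
This is the Codazzi equation for $B$.

At $\Sigma$, take $e_i$ normal and $e_j$ tangent in \eqref{e1.5}. Then $z(e_j,\cdot)=0$, and so $z=0$ because $z$ is trace-free. Thus $K_i=S$ on $\Sigma$, and $S=K_\sigma$ by the Gauss equation.
\end{proof}

We now come to the pointwise form of \eqref{e0.1}.

\begin{lemma}\label{l1.2}
One has
\begin{equation}\label{e1.6}
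\Delta S=-\tfrac12|z|^2=-|\bar W|^2,\qquad \dv\bigl(\rho^2\,d(S/\rho)\bigr)=\rho\,Q .
\end{equation}
If $A$ is the area of $\sigma$, then
\begin{equation}\label{e1.7}
\int_M\rho\,Q=2\pi\chi(\Sigma),\qquad 3\int_M\rho\,S=A .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e1.1}, $\nabla\xi=-\frac12\Ric-\xi\otimes\xi$. The contracted Bianchi identity gives $\dv z=dS=z(\xi)$. Taking the divergence of \eqref{e1.3}, we find
\[
\Delta S=z(\xi,\xi)+\langle z,\nabla\xi\rangle=-\tfrac12|z|^2 .
\]
It follows that
\[
\dv(\rho\,dS-S\,d\rho)=\rho(3S^2-\tfrac12|z|^2)=\rho Q .
\]
On $\Sigma$ we have $S=K_\sigma$ and $\partial_n\rho=-1$, where $n$ is the outward normal. Integrating the last identity, and also $\Delta\rho=-3S\rho$, gives \eqref{e1.7}.
\end{proof}

\begin{remark}
By \eqref{e1.1}, $\Delta\rho^{-2}=6\rho^{-4}$. So the Chern-Gauss-Bonnet integrand of $g$ is
\[
(|W|^2+6)\,d\!\vol_g=\Delta(\rho^{-2}-S)\,dt\,d\!\vol_h .
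\]
The singular term $\rho^{-2}$ accounts exactly for the volume, and the smooth term $S$ for the Weyl curvature. Since $\chi(X)=0$, formula \eqref{e0.1} says that $6V=\int_{\partial X}\partial_nS$. In other variables, the first equation in \eqref{e1.6} is the divergence identity of \cite{BGH,W}. Its relation to the renormalized volume and the vacuum energy is discussed in \cite{GW,HW}.
\end{remark}

We record one more equation. Since $B$ is Codazzi and trace-free, commuting derivatives gives the Simons identity
\begin{equation}\label{e1.8}
\Delta B_{jk}=R_{jl}B_{lk}-R_{jikl}B_{il}.
\end{equation}
Differentiating \eqref{e1.3} gives $D^2S=\nabla_{\nabla\rho}B-\frac12z\circ\Ric$. Expanding $\Delta(\rho B)$, we obtain the Bach equation in the form
\begin{equation}\label{e1.9}
\Delta z=2D^2S+R*z ,
\end{equation}
where $R*z$ is bilinear in the curvature and $z$, with universal coefficients.

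\section{Boundary Control of the Curvature.}

The next computation is in the spirit of the maximum principle for the curvature of 3-dimensional Ricci flows and solitons \cite{H,I}. Here the equation has first order terms of the wrong sign. We remove them by letting the test vector rotate, a device used by Andrews \cite{An} for curvature flows.

\begin{proposition}\label{p2.1}
Near each interior point $p$ there is a smooth function $\kappa\ge K_1$ such that, at $p$, one has $\kappa=K_1$ and
\begin{equation}\label{e2.1}
\Delta\kappa=2\xi_1\kappa_1-2\xi_2\kappa_2-2\xi_3\kappa_3-(K_2-K_1)(K_3-K_1).
\end{equation}
Here $\xi_i$ and $\kappa_i$ are the components of $\xi$ and $d\kappa$ in an orthonormal eigenbasis $e_i$ of $E$ at $p$. In particular $\Delta\kappa\le2|\xi|\,|d\kappa|$ at $p$.
\end{proposition}

\begin{proof}
Choose a unit vector field $e$ near $p$ such that, at $p$,
\begin{equation}\label{e2.2}
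e=e_1,\qquad \nabla_{e_1}e=-(\xi_2e_2+\xi_3e_3),\qquad \nabla_{e_2}e=\nabla_{e_3}e=0 .
\end{equation}
Put $\kappa=E(e,e)$. Then $\kappa\ge K_1$, with equality at $p$. No assumption is needed on the multiplicity of $K_1$. From now on we compute at $p$, and write
\[
\delta_i=K_i-K_1=z_1-z_i\ge0,\qquad \beta_i=\rho\,\nabla_iB_{11}.
\]

The form $E-K_1(p)h$ annihilates $e_1$ at $p$. Hence $\kappa_i=\nabla_iE_{11}$, and the second derivatives of $e$ do not contribute to $\Delta\kappa$. By \eqref{e2.2},
\begin{equation}\label{e2.3}
\Delta\kappa=(\Delta E)_{11}-4\sum_{j=2,3}\xi_j\nabla_1E_{1j}+2\sum_{j=2,3}\delta_j\xi_j^2 .
\end{equation}

Recall that $E=Sh-\rho B$ and $S_i=z_i\xi_i$. Thus $\kappa_i=z_i\xi_i-z_1\xi_i-\beta_i$, that is,
\begin{equation}\label{e2.4}
-\beta_i=\kappa_i+\delta_i\xi_i .
\end{equation}
For $j=2,3$, the Codazzi equation then gives
\begin{equation}\label{e2.5}
\nabla_1E_{1j}=-\rho\nabla_1B_{1j}=-\beta_j=\kappa_j+\delta_j\xi_j .
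\end{equation}

The planes $e_1\wedge e_2$ and $e_1\wedge e_3$ have curvature $K_3$ and $K_2$ respectively. So \eqref{e1.8} and $\operatorname{tr}z=0$ give
\[
\rho(\Delta B)_{11}=K_3\delta_2+K_2\delta_3=3Sz_1+z_1^2+2z_2z_3 .
\]
By Lemma \ref{l1.2}, $\Delta S=-\frac12|z|^2=-z_1^2+z_2z_3$, while $(\Delta\rho)B_{11}=-3Sz_1$. Therefore
\begin{align*}
(\Delta E)_{11}&=\Delta S-(\Delta\rho)B_{11}-\rho(\Delta B)_{11}-2\sum_i\xi_i\beta_i\\
&=-(2z_1^2+z_2z_3)+2\sum_i\xi_i(\kappa_i+\delta_i\xi_i).
\end{align*}
Note that $2z_1^2+z_2z_3=\delta_2\delta_3$ and $\delta_1=0$. Substitute this expression and \eqref{e2.5} in \eqref{e2.3}. The terms $\delta_j\xi_j^2$ occur with total coefficient $2-4+2=0$, and what remains is \eqref{e2.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.2}]
The function $K_1$ is continuous on $M$ and equals $K_\sigma$ on $\Sigma$. If \eqref{e0.4} fails, the set $Y$ on which $K_1$ is minimal is a compact subset of the interior.

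We use Hopf's argument. Choose a small closed geodesic ball in the interior which meets $Y$ in a single point $y$, lying on its boundary. Let $a$ be its radius and $r$ the distance to its center. For $\alpha$ large, $\phi=e^{-\alpha r^2}-e^{-\alpha a^2}$ satisfies $\Delta\phi>2|\xi||d\phi|$ on a small closed ball $U$ about $y$. For small $\epsilon>0$, we have $K_1-\epsilon\phi>K_1(y)$ on $\partial U$. So $K_1-\epsilon\phi$ has a local minimum at an interior point $p$ of $U$.

With $\kappa$ as in Proposition \ref{p2.1}, the function $\kappa-\epsilon\phi$ also has a local minimum at $p$. There $d\kappa=\epsilon\,d\phi$, and
\[
\Delta\kappa\ge\epsilon\Delta\phi>2|\xi||d\kappa| .
\]
This contradicts Proposition \ref{p2.1} and proves \eqref{e0.4}.

If $K_\sigma\ge0$, then $0\le K_i\le3S$, and $S\rho^2\le1$ by \eqref{e1.1}. The eigenvalues \eqref{e1.2} therefore lie between $-1-\frac12S\rho^2\ge-\frac32$ and $-1+S\rho^2\le0$.
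\end{proof}

Theorem \ref{t0.2} gives a sign to the integrand $Q$ in \eqref{e1.7}. This settles the flat case.

\begin{proof}[Proof of Theorem \ref{t0.1}(ii)]
Here $K_i\ge0$ and $\int\rho Q=0$. Hence $Q=0$, which means that $K_1=K_2=0$ and $K_3=3S$.

Since $S$ and $z$ vanish on $\Sigma$, both $Z=S/\rho$ and $B$ are smooth on $M$. By \eqref{e1.6}, $\dv(\rho^2dZ)=0$. Multiplying by $Z$ and integrating shows that $Z$ is constant. It is positive by \eqref{e1.7}, and we write $Z=\rho_0^{-3}$.

It follows that $B=Z(h-3\nu\otimes\nu)$, for a unit vector field $\nu$ defined up to sign. The Codazzi equation, applied to $\nu$ and a vector $v\perp\nu$, reads
\[
\nabla_v\nu=\langle\nabla_\nu\nu,v\rangle\,\nu .
\]
The two sides are orthogonal, so both vanish and $\nu$ is parallel. Since $dS=Z\,d\rho$, equation \eqref{e1.3} gives $\nu(\rho)=0$. With $f=1-(\rho/\rho_0)^3$, the equations \eqref{e1.1} become
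\begin{equation}\label{e2.6}
|d\rho|^2=f,\qquad D^2\rho=\tfrac12f'\,(h-\nu\otimes\nu).
\end{equation}

On $\Sigma$, the field $\nu$ is tangent and parallel, so we may write $\sigma=dx^2+dy^2$ with $\nu=\partial_y$. The flow of $\nabla\rho/f$ identifies $\{\rho<\rho_0\}$ with $\Sigma\times[0,\rho_0)$. By \eqref{e2.6}, the metric there is $f^{-1}d\rho^2+f\,dx^2+dy^2$.

The rest of $M$ is the critical set $\{\rho=\rho_0\}$. It is invariant under $\nu$, and $D^2\rho$ is negative definite on $\nu^\perp$. So it consists of finitely many closed integral curves of $\nu$. Consider the leaf of $\nu^\perp$ through a point of this set. The nearby level curves of $\rho$ in the leaf are simple closed $x$-lines. Thus the $x$-lines close up in $\Sigma$, say with length $\ell$. These level curves are circles of length $\ell\sqrt f$ and of radius asymptotic to $2\sqrt f/|f'(\rho_0)|$. Smoothness therefore forces $\ell=4\pi\rho_0/3$, and the filling is the soliton \eqref{e0.3}.

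Finally, solitons belonging to different primitive classes, taken up to sign, are distinguished by the kernel of $H_1(\Sigma)\to H_1(M)$.
\end{proof}

The same reasoning gives a short proof of the uniqueness of AdS, which is the starting point of \S3.

\begin{lemma}\label{l2.2}
The only static filling of the unit round sphere is AdS.
\end{lemma}

\begin{proof}
We have $K_i\ge1$, and hence $Q\ge K_1+K_2+K_3=3S$, with equality only if every $K_i=1$. By \eqref{e1.7}, $\int\rho Q=4\pi=3\int\rho S$. So $h$ has constant curvature $1$, and \eqref{e1.1} gives $D^2\rho=-\rho h$ and $\max\rho=1$.

Along a unit speed geodesic from a maximum point, $\rho=\cos r$. These geodesics are gradient lines of $\rho$, so they do not meet again, and they reach $\Sigma$ at $r=\pi/2$. Thus $(M,h)$ is the hemisphere.
\end{proof}

\section{Compactness and Uniqueness.}

To continue from the round metric, we need to know that static fillings can neither degenerate nor bifurcate. Both facts come from Theorem \ref{t0.2}.

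\begin{proposition}\label{p3.1}
Let $\sigma_i\to\sigma$ in $C^\infty$ on $\Sigma=S^2$, with $K_{\sigma_i}\ge0$, and let $(M_i,h_i,\rho_i)$ be static fillings of $\sigma_i$. Then a subsequence converges smoothly up to the boundary to a static filling of $\sigma$, modulo diffeomorphisms fixing $\Sigma$.
\end{proposition}

\begin{proof}
We drop the index $i$. All constants are independent of it. Let $d$ be the distance to $\Sigma$, and let $D$ be the diameter of $\Sigma$. By Theorem \ref{t0.2}, $h$ has non-negative curvature. So by \eqref{e1.1}, $\rho$ is concave, $|d\rho|\le1$ and $\rho\le d$. Following the geodesic in the direction $-\nabla\rho$ for time $d$, concavity also gives $|d\rho|\le\rho/d$.

We use two closed manifolds. One is the double of $M$. The other is the 5-manifold $N$ obtained from $M\times S^2$ by collapsing the spheres over $\Sigma$, with the metric $h+\rho^2g_{S^2}$. In Fermi coordinates, $h=dr^2+\sigma_r$ with $\sigma_r=\sigma+O(r^2)$, and $\rho=r+O(r^3)$. Hence both closed manifolds carry $C^2$ metrics. The comparison results quoted below apply to them by smooth approximation in $C^2$.

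\medskip
\noindent\emph{Step 1. There is no collapse.}
Petrunin \cite{P} proved that in a complete $n$-manifold with sectional curvature at least $-1$, the integral of the scalar curvature over a unit ball is at most $C(n)$. The set $\{d\le2\}$ lies in a ball of radius $D+3$. After rescaling the double, we obtain $\int_{\{d\le2\}}S\le C$. Also $\vol\{d\le2\}\le2A$, since $\Ric\ge0$ and $\Sigma$ is totally geodesic.

Let $m=\rho(p)$ be the maximum of $\rho$ on $\{d\le2\}$. Multiply $\Delta\rho=-3S\rho$ by $\eta=\min\{1,(2-d)_+\}$ and integrate:
\[
A=3\int\eta S\rho-\int\langle d\eta,d\rho\rangle\le(3C+2A)\,m .
\]
Thus $c\le m\le2$ for a constant $c>0$.

Put $R_0=D+3$, and let $J(r,\theta)\,dr\,d\theta$ be the volume element along minimizing geodesics from $p$. For small $\epsilon$, every point of $\{d<\epsilon\}$ has $\rho\le\epsilon$ and $m/2\le r\le R_0$. If two such points lie on one geodesic, at distances $r_1<r_2$, then concavity gives $\epsilon\ge m(1-r_1/r_2)$. So $r_2-r_1\le\epsilon R_0/m$.

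Since $J/r^2$ is non-increasing, at these points we also have
\[
J(r,\theta)\le24R_0^2m^{-3}\int_0^{m/2}J(r',\theta)\,dr' .
\]
Hence $\vol\{d<\epsilon\}\le24\,\epsilon R_0^3m^{-4}\vol B_p(m/2)$. Dividing by $\epsilon$ and letting $\epsilon\to0$ gives
\begin{equation}\label{e3.1}
\vol B_p(m/2)\ge\frac{Am^4}{24R_0^3}.
\end{equation}
Note that $\rho\ge m/2$ on this ball.

\medskip
\noindent\emph{Step 2. The curvature is bounded.}
The Ricci curvature of $N$ is $\Ric-2\rho^{-1}D^2\rho=2\Ric$ in horizontal directions. In vertical directions it is $(1-|d\rho|^2)\rho^{-2}-\rho^{-1}\Delta\rho=4S$. So it is non-negative.

On functions from $M$, the Laplacian of $N$ is $\Delta_Nu=\rho^{-2}\dv(\rho^2du)$. By \eqref{e1.6} and \eqref{e1.1},
\[
\Delta_N\frac S\rho=\frac Q\rho\ge0,\qquad \Delta_N\frac1\rho=\frac{3S}\rho,\qquad \Delta_N\rho=\frac2\rho-5S\rho .
\]
Fix a constant $k$ larger than all $\max K_{\sigma_i}$, and put $F=(S-k)/\rho+\frac32k^2\rho$. Then
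\[
\Delta_NF\ge-3k\,\frac{S-k}\rho-\frac{15}2k^2S\rho\ge-3kF-\frac{15}2k^2(\rho^2F+k\rho).
\]
Moreover $F\to-\infty$ at $\Sigma$. Thus $u=1+F_+$ is Lipschitz on $N$, and equals $1$ near $\Sigma$.

Let $\hat p\in N$ lie over $p$, and let $R\ge4$. On $B_{\hat p}(2R)$ we have $\rho\le2+2R$, and so $\Delta_Nu\ge-C_Ru$ weakly. Under a lower Ricci bound, non-negative solutions of such an inequality satisfy the mean value inequality, cf.\ \cite{SC}:
\[
\sup_{B_{\hat p}(R)}u\le\frac{C_R}{\vol B_{\hat p}(2R)}\int_{B_{\hat p}(2R)}u .
\]

The ball $B_{\hat p}(2R)$ contains the preimage of $B_p(m/2)$, so its volume is bounded below by \eqref{e3.1}. On this ball $u\le S/\rho+C_R$. By \eqref{e1.7},
\[
\int_NS/\rho=4\pi\int_M\rho S=\frac{4\pi}{3}A .
\]
Therefore $F\le C_R$, and hence $S\le C_R$, on $B_p(R)$. Since $0\le K_i\le3S$, the full curvature is bounded there.

\medskip
\noindent\emph{Step 3. Higher derivatives are bounded.}
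By Step 2, \eqref{e3.1} and \cite{CGT}, the injectivity radius of the double is bounded below at bounded distance from $p$. So there are harmonic charts of uniform size in which $h$ is bounded in $W^{2,q}$, for any fixed $q<\infty$, cf.\ \cite{A3}.

For a chart centered on $\Sigma$, arrange that the $dx^a$ are orthonormal at the center, with $dx^0$ normal to $\Sigma$. Replace $x^0$ by its odd part under reflection in $\Sigma$, and $x^1,x^2$ by their even parts. These are again harmonic coordinates, on a smaller ball of uniform size, and $\Sigma=\{x^0=0\}$. By the Bochner formula, the functions $h^{ab}=\langle dx^a,dx^b\rangle$ satisfy
\begin{equation}\label{e3.2}
\Delta h^{ab}=2\Ric(dx^a,dx^b)+2\langle D^2x^a,D^2x^b\rangle .
\end{equation}
By parity, $h^{01}=h^{02}=0$ on $\Sigma$, and $\partial_0h^{ab}=0$ on $\Sigma$ for the other components. From \S1 we also have the Dirichlet problems
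\begin{equation}\label{e3.3}
\Delta S=-\tfrac12|z|^2,\quad S|_\Sigma=K_\sigma;\qquad\quad \Delta z=2D^2S+R*z,\quad z|_\Sigma=0 .
\end{equation}
All covariant derivatives of $K_\sigma$ are bounded. So in these charts $K_\sigma$ is bounded in $C^{l+1,\alpha}$ whenever $h$ is bounded in $C^{l,\alpha}$.

The $L^q$ estimates for \eqref{e3.3} bound first $S$, and then $z$, in $W^{2,q}$. For $q$ large, \eqref{e3.2} then bounds $h$ in $C^{2,\alpha}$. Suppose next that $h$ is bounded in $C^{l,\alpha}$, with $l\ge2$. The Schauder estimates for \eqref{e3.3} bound $S$, and then $z$, in $C^{l,\alpha}$. Those for \eqref{e3.2} then bound $h$ in $C^{l+1,\alpha}$. So all derivatives of $h$ are bounded up to $\Sigma$, on slightly smaller charts. Interior charts are treated in the same way. By \eqref{e1.1}, the derivatives of $\rho$ are bounded as well.

\medskip
\noindent\emph{Step 4. The limit is compact.}
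A subsequence now converges smoothly, in the pointed sense, to a complete solution $(M,h,\rho)$ of \eqref{e1.1}. It has non-negative curvature and compact totally geodesic boundary. The limit $\rho$ is non-negative and superharmonic, with $|d\rho|=1$ on $\partial M$. So it is positive in the interior.

Since $\sigma_i\to\sigma$, the resulting diffeomorphisms $\partial M\to\Sigma$ subconverge smoothly to an isometry onto $(\Sigma,\sigma)$. We use it to identify $\partial M$ with $\Sigma$. After corrections tending to the identity, the diffeomorphisms realizing the convergence fix $\Sigma$ and preserve Fermi coordinates near it.

A complete non-compact manifold with $\Ric\ge0$ and compact minimal boundary is a product $\partial M\times[0,\infty)$, by \cite{K}. In our case this would give $0=\Ric(n,n)=2K_\sigma$ on $\Sigma$, by Lemma \ref{l1.1}. That is impossible on $S^2$. Hence $M$ is compact.
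\end{proof}

Next we recall the local theory. Let $g$ be an AHE metric on a compact 4-manifold $X$, with smooth compactification $\rho^2g$ and boundary metric $\gamma$. If $g$ has non-positive sectional curvature, its linearized Einstein operator has no $L^2$ kernel. The inverse function theorem in a fixed gauge then gives (A) and (B) below, for any sequence $\gamma_i\to\gamma$ in $C^\infty$. For these we refer to \cite[\S I.4]{B} and \cite[Thm.~A]{L}, cf.\ also \cite[\S2]{A2}. Statement (C) is the regularity theorem of \cite{CDLS}.

\begin{enumerate}
\item[(A)] For large $i$ there are Einstein metrics $g_i$ such that $\rho^2g_i$ is $C^2$ on $X$, induces $\gamma_i$, and converges uniformly to $\rho^2g$. As the unique small solutions of the gauged equation, the $g_i$ inherit any compact group of symmetries common to $g$, $\rho$ and the $\gamma_i$.
\item[(B)] Let $g_i'$ and $g_i''$ be Einstein metrics such that $\rho^2g_i'$ and $\rho^2g_i''$ induce $\gamma_i$ and converge smoothly to $\rho^2g$. Then for large $i$ they are isometric, by a map extending to the identity on $\partial X$.
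\item[(C)] In dimension four, a $C^2$ conformally compact Einstein metric with smooth boundary metric has the form $r^{-2}(dr^2+\gamma_r)$ near the boundary, after a $C^1$ change of collar. The family $\gamma_r$ is smooth up to $r=0$.
\end{enumerate}

\begin{lemma}\label{l3.2}
Let $(M,h,\rho)$ be a static filling of $\sigma$, where $K_\sigma\ge0$, and let $\sigma_i\to\sigma$ in $C^\infty$.

(i) For large $i$ there are static fillings $(M,h_i,\rho_i)$ of $\sigma_i$, with $h_i\to h$ and $\rho_i\to\rho$ uniformly.

(ii) Any two sequences of static fillings of $\sigma_i$ which converge to $(M,h,\rho)$ as in Proposition \ref{p3.1} coincide for large $i$.
\end{lemma}

\begin{proof}
By Theorem \ref{t0.2}, the metric \eqref{e0.2} has non-positive curvature. So (A) and (B) apply, with $\gamma_i=dt^2+\sigma_i$. The group $O(2)$ acts on $X$ by rotations and reflections of $t$.

(i) The metrics in (A) are $O(2)$-invariant. They therefore have the form $\rho_i^{-2}(dt^2+h_i)$, with $\rho_i^{-1}=|\partial_t|_{g_i}$, and $h_i\to h$, $\rho_i\to\rho$ uniformly. The collar in (C) is canonically determined by $g_i$ and $\gamma_i$, so the family $\gamma_r$ is $O(2)$-invariant too. Hence $h_i$ and $\rho_i$ are smooth up to the boundary in this collar.

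(ii) By (B), the two Einstein metrics differ by an isometry which is the identity on $\partial X$. By uniqueness of the collar, an isometry between AHE metrics is determined by its boundary values. So this isometry commutes with $O(2)$. It preserves $|\partial_t|$, and descends to an equivalence of the static fillings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.1}(i)]
By uniformization, $\sigma=e^{2\psi}\sigma_0$ with $\sigma_0$ a unit round metric. The metrics $\sigma_s=e^{2s\psi}\sigma_0$, for $0\le s\le1$, have curvature
\[
K_{\sigma_s}=e^{-2s\psi}\bigl(1-s+s\,e^{2\psi}K_\sigma\bigr)\ge0 .
\]
Let $I$ be the set of $s$ for which $\sigma_s$ has exactly one static filling, and this filling is a ball. By Lemma \ref{l2.2}, $0\in I$.

To see that $I$ is open, let $s_i\to s\in I$. By Lemma \ref{l3.2}(i), $\sigma_{s_i}$ has a filling by a ball for large $i$. Suppose that infinitely many $\sigma_{s_i}$ had two distinct fillings. By Proposition \ref{p3.1}, both sequences would subconverge to the unique filling of $\sigma_s$. This contradicts Lemma \ref{l3.2}(ii).

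To see that $I$ is closed, let $s_i\in I$ and $s_i\to s$. By Proposition \ref{p3.1}, $\sigma_s$ has a filling $(M,h,\rho)$ by a ball. Let $(M',h',\rho')$ be any filling of $\sigma_s$. Lemma \ref{l3.2}(i) deforms these to fillings $(M,h_i,\rho_i)$ and $(M',h_i',\rho_i')$ of $\sigma_{s_i}$. Since $s_i\in I$, there are isometries $\phi_i:(M,h_i)\to(M',h_i')$ which fix $\Sigma$ and satisfy $\rho_i'\circ\phi_i=\rho_i$.

The metrics converge uniformly on compact manifolds. So by the Arzel\`a-Ascoli theorem, the $\phi_i$ subconverge to an isometry $\phi:(M,h)\to(M',h')$ which fixes $\Sigma$ and satisfies $\rho'\circ\phi=\rho$. The two fillings are thus the same, and $s\in I$.

It follows that $I=[0,1]$. The case $s=1$ is the theorem.
\end{proof}

\end{document}
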